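\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{subsection}
\newcommand{\reals}{{\bf R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}
\title[Large values of the spectral function]
{Large values of the spectral function and of the remainder in local Weyl's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed non-flat manifold of nonpositive curvature, and on every closed manifold with Anosov geodesic flow, we show that the spectral function at any two distinct points is
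$\Omega_\pm\big(\lambda^{(n-1)/2}\sqrt{\log\lambda\,\log\log\log\lambda}/\log\log\lambda\big)$.
The same holds for the oscillatory remainder in local Weyl's law. This replaces the pressure exponent of Jakobson and Polterovich by $1/2$. For random negatively curved metrics we obtain the larger order $\lambda^{(n-1)/2}\sqrt{\log\lambda/\log\log\lambda}$. We prove that this order and its explicit constant are exact for the smoothed spectral function.
\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Spectral function and local Weyl's law}
Throughout, $X$ is a smooth closed connected Riemannian manifold of dimension $n\ge2$ and volume $V$. Choose a real orthonormal basis of Laplace eigenfunctions, $\Delta\phi_i=\lambda_i\phi_i$, and put
$$N_{x,y}(\lambda)=\sum_{\sqrt{\lambda_i}\le\lambda}\phi_i(x)\phi_i(y).$$
Write $\sigma_n$ for the volume of the Euclidean unit ball and $a_j(x)$ for the local heat invariants. The remainder in local Weyl's law is $R_x(\lambda)=N_{x,x}(\lambda)-(2\pi)^{-n}\sigma_n\lambda^n$, and its oscillatory part is
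\begin{equation}\label{osc}
R^{osc}_x(\lambda)=N_{x,x}(\lambda)-\frac1{(4\pi)^{n/2}}\sum_{0\le j<n/2}\frac{a_j(x)\,\lambda^{n-2j}}{\Gamma(\frac n2-j+1)} .
\end{equation}
To treat all pairs of points together, set $R_{x,y}=N_{x,y}$ for $x\ne y$, $R_{x,x}=R_x^{osc}$, and
$$F_{x,y}(\lambda)=\lambda^{-\frac{n-1}2}R_{x,y}(\lambda).$$
We abbreviate $\log_2=\log\log$ and $\log_3=\log\log\log$. The notation $f=\Omega(g)$ stands for $\limsup |f|/g>0$, and $f=\Omega_\pm(g)$ for $\limsup(\pm f)/g>0$ with each of the two signs.

\subsection{The pressure exponent}
Suppose that $X$ is negatively curved. Let $G^t$ be the geodesic flow, $h$ its topological entropy, $\cH$ the infinitesimal expansion rate of unstable volume, and $P$ the topological pressure. Extending work of Karnaukh \cite{K}, Jakobson and Polterovich \cite{JP} proved that for all $x,y$ and all $\delta>0$,
\begin{equation}\label{JP}
F_{x,y}(\lambda)=\Omega\left((\log\lambda)^{\frac{P(-\cH/2)}{h}-\delta}\right).
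\end{equation}
To our knowledge this is the best general bound available. Pressure is convex, $P(0)=h$ and $P(-\cH)=0$, so $P(-\cH/2)/h\le1/2$. Equality holds only if the Liouville measure has maximal entropy. On surfaces this forces constant curvature \cite{Ka}.

\subsection{Estimates for all metrics}
Our first result gives the exponent $1/2$ regardless of the pinching, produces values of both signs, and does not require negative curvature.

\begin{theorem}\label{main}
Assume that $X$ has nonpositive sectional curvature and is not flat, or that the geodesic flow of $X$ is Anosov. There is $c=c(X)>0$ such that for all $x,y\in X$, all $\Lambda\ge\Lambda_0(x,y)$ and each choice of sign,
$$\sup_{\sqrt\Lambda\le\lambda\le\Lambda}\pm F_{x,y}(\lambda)\ \ge\ c\,\frac{\sqrt{\log\Lambda\,\log_3\Lambda}}{\log_2\Lambda}.$$
In particular $N_{x,y}(\lambda)$, $x\neq y$, and $R_x^{osc}(\lambda)$ are
$$\Omega_\pm\left(\lambda^{\frac{n-1}2}\,\frac{\sqrt{\log\lambda\,\log_3\lambda}}{\log_2\lambda}\right).$$
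\end{theorem}

The difference $R_x-R_x^{osc}$ is a polynomial. It vanishes for $n=2$ and is $O(\lambda)$ for $n=3$. Hence the last bound holds for $R_x$ with both signs if $n\le3$, and with at least one sign in every dimension. Theorem \ref{main} is proved in section \ref{sec:main}.

\subsection{A sharp estimate for random metrics}\label{random}
Let $g_0$ be a negatively curved metric on $X$, with distance $d_0$. Fix a smooth function $0\le\psi\le1$ that equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. For each integer $j$ choose a maximal $e^{-j}$-separated set $\{z_{j,i}\}\subset X$ and put $\psi_{j,i}=\psi(e^jd_0(\cdot,z_{j,i}))$. With $\xi_{j,i}$ independent and uniform on $[-1,1]$, define
\begin{equation}\label{metric}
g=e^{2\varphi}g_0,\qquad \varphi=\sum_{j\ge j_0}j^{-j}\sum_i\xi_{j,i}\,\psi_{j,i}.
\end{equation}
The $j$-th level of this sum has $C^s$ norm $O_s(j^{-j}e^{sj})$. For large $j_0$, which we assume, all these metrics are therefore smooth and negatively curved. They tend to $g_0$ in $C^\infty$ as $j_0\to\infty$.

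Let $h_L$ be the entropy of the Liouville probability measure of $g$, let $V$ be the volume of $g$, and set
$$c_n=\frac2{(2\pi)^{(n+1)/2}},\qquad \mathfrak c(g)=c_n\sqrt{\frac{n\sigma_n\,h_L}{V}}.$$
For a Schwartz function $k$ write $\widehat k(t)=\int k(s)e^{-ist}ds$ and $k_T(s)=Tk(Ts)$. In convolutions, functions of $\lambda>0$ are extended to $\reals$ as odd functions.

\begin{theorem}\label{sharp}
Let $0<a<1$, and let $k\ge0$ be an even Schwartz function with $\int k=1$ and $\operatorname{supp}\widehat k\subset[-1,1]$. For almost every metric \eqref{metric}, almost every $(x,y)\in X\times X$ and each choice of sign,
\begin{equation}\label{lower}
\limsup_{\lambda\to\infty}\frac{\pm N_{x,y}(\lambda)}{\lambda^{\frac{n-1}2}\sqrt{\log\lambda/\log_2\lambda}}\ \ge\ \mathfrak c(g),
\end{equation}
and
\begin{equation}\label{exact}
\limsup_{\lambda\to\infty}\ \sup_{1\le T\le(\log\lambda)^a}\ \frac{\pm (k_T*N_{x,y})(\lambda)}{\lambda^{\frac{n-1}2}\sqrt{\log\lambda/\log_2\lambda}}\ =\ \mathfrak c(g).
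\end{equation}
\end{theorem}
The proof is given in section \ref{sec:sharp}.

\subsection{Discussion}
The convolution $k_T*N_{x,y}$ is the part of the spectral function determined by the wave kernel up to time $T$. Both \eqref{JP} and Theorem \ref{main} use only times $T=O(\log_2\lambda)$. By \eqref{exact}, the exponent $1/2$ cannot be raised for such averages, even if times up to $(\log\lambda)^a$ are allowed. The exclusion of flat manifolds also appears necessary. On the square $2$-torus $R_x$ is the error in the circle problem, whose conjectured maximal order is $\lambda^{1/2}(\log\lambda)^{1/4+o(1)}$ \cite{S1,La}.

Two questions are left open. First, we expect the order in \eqref{lower} to be reached for every negatively curved metric, and Theorem \ref{main} misses it by the factor $\sqrt{\log_2\lambda/\log_3\lambda}$. Second, we prove no upper bound for the unsmoothed function. The known ones are larger by a power of $\lambda$: see \cite{Be,Ke} for all pairs of points and \cite{Di} for almost all pairs. Bounds on average are obtained in \cite{LPS}.

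As in \cite{K,JP}, we start from a sum over geodesic segments with positive amplitudes. In \cite{JP} the Dirichlet principle aligns the phases of all segments up to a given length, which is why $h$ appears in \eqref{JP}. We select segments by their Jacobian instead, and show that at least $ce^u$ of them have Jacobian at most $e^u$. The other terms are handled by positivity, through Soundararajan's resonance method \cite{S2}. This method was applied to general positive trigonometric sums by Sourmelidis, Mahatab and Lamzouri \cite{So,Ma,La}.

The division into blocks that gains the factor $\sqrt{\log_3\lambda}$ follows Bondarenko and Seip \cite{BS}. Our resonator is modelled on the use of eigenfunctions of Hamming balls in coding theory \cite{FT,NS}. The restriction to positive frequencies by a convolution comes from \cite{S1}. For other uses of random perturbations in the study of length spectra and smoothed counting functions, see \cite{DK,Mo}.

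\section{Wave equation techniques}
\subsection{Notation}
In sections 2--4, $X$ is as in Theorem \ref{main}. It has no conjugate points; in the Anosov case this is Klingenberg's theorem \cite{Kl}. Let $M$ be the universal cover and $\Gamma$ the deck group. We use the same letters for $x,y$ and their lifts, taking equal lifts if $x=y$. Positive constants $c,C$ may change from line to line.

Along the geodesic $\gamma_v$ with unit initial vector $v$, let $A(t)$ solve the normal Jacobi equation $A''+\mathcal KA=0$ with $A(0)=0$, $A'(0)=I$. If $p=\gamma_v(0)$ and $q=\gamma_v(t)$, put
$$J(p,q)=J(v,t)=\det A(t).$$
Then $J(p,q)=J(q,p)$, and the volume element in polar coordinates is $J\,dt\,dv$. The matrix $U=A'A^{-1}$ is symmetric and satisfies
\begin{equation}\label{riccati}
U'+U^2+\mathcal K=0,\qquad \partial_t\log J=\tr U,\qquad \|U(t)\|\le C\quad(t\ge1).
\end{equation}
The last inequality is Green's bound, see \cite[\S2]{E}. Also $J\ge c$ for $t\ge1$, by Rauch's theorem or by \eqref{anosov} below. For $\omega\in\Gamma$ with $\omega y\ne x$ set
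$$r_\omega=d(x,\omega y),\qquad J_\omega=J(x,\omega y),\qquad b_\omega=\frac1{r_\omega\sqrt{J_\omega}}.$$
Fix $C_1\ge1$ such that $\#\{\omega:r_\omega\le t\}\le Ce^{C_1t}$.

\subsection{Parametrix}
Let $\mathcal J_\alpha$ be the Bessel function. For integers $0\le\nu\le n/2$ and for $\mu>0$ put
$$P_\nu(\mu,r)=2^{-\nu}(2\pi)^{-n/2}(\mu/r)^{\frac n2-\nu}\mathcal J_{\frac n2-\nu}(\mu r),$$
so that $P_\nu(\mu,0)=(4\pi)^{-n/2}\mu^{n-2\nu}/\Gamma(\frac n2-\nu+1)$. For an odd function $f$ write $\mathcal Cf(t)=\frac12\int e^{-it\mu}df(\mu)$. Thus $\mathcal CN_{x,y}$ is the kernel of $\cos t\sqrt\Delta$, and
$$\mathcal CP_\nu(t,r)=\frac{|t|\,(t^2-r^2)_+^{\nu-\frac{n+1}2}}{\pi^{\frac{n-1}2}\,4^\nu\,\Gamma(\nu-\frac{n-1}2)}$$
is the $\nu$-th Hadamard distribution, supported in $|t|\ge r$.

We use the Hadamard parametrix with B\'erard's bounds \cite{Be}, which hold on every closed manifold without conjugate points \cite{Bo} (see also \cite[\S3]{Ke}):
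\begin{equation}\label{param}
\mathcal CN_{x,y}(t)=\sum_{\omega\in\Gamma}\ \sum_{0\le\nu\le n/2}u_\nu(x,\omega y)\,\mathcal CP_\nu\big(t,d(x,\omega y)\big)+\rho(t).
\end{equation}
Here $|\rho(t)|\le Ce^{C|t|}$, $|u_\nu(p,q)|\le Ce^{Cd(p,q)}$, $u_\nu(x,x)=a_\nu(x)$ and $u_0=(d^{\,n-1}/J)^{1/2}$. The Hadamard terms with $\nu>n/2$ are locally bounded functions and have been included in $\rho$.

\subsection{The pretrace formula}
Put $\beta=(n-1)\pi/4$.

\begin{prop}\label{pretrace}
Let $k$ be a Schwartz function with $\operatorname{supp}\widehat k\subset[-1,1]$. For fixed $x,y$, and uniformly in $\lambda\ge2$ and $1\le T\le\lambda$,
\begin{multline*}
\lambda^{-\frac{n-1}2}(k_T*R_{x,y})(\lambda)=\frac{c_n}{2i}\sum_{\omega y\ne x}b_\omega\Big[\widehat k\Big(\frac{r_\omega}T\Big)e^{i(\lambda r_\omega-\beta)}-\widehat k\Big(-\frac{r_\omega}T\Big)e^{-i(\lambda r_\omega-\beta)}\Big]\\
+O\big(e^{CT}\lambda^{-1/2}\log\lambda\big).
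\end{multline*}
\end{prop}
\pf For $f=N_{x,y}$ or $f=P_\nu(\cdot,r)$, Fourier inversion gives
$$(k_T*f)(\lambda)=\frac1\pi\int\mathcal Cf(t)\,w(t)\,dt,\qquad w(t)=\frac{\widehat k(t/T)e^{i\lambda t}-\widehat k(-t/T)e^{-i\lambda t}}{2it}.$$
The function $w$ is smooth, supported in $[-T,T]$, and $O(\min(\lambda,|t|^{-1}))$. Pair \eqref{param} with $w$. The term $\rho$ contributes $O(e^{CT}\log\lambda)$, and only those $\omega$ with $d(x,\omega y)\le T$ occur.

If $x=y$, the identity element contributes the convolution of $k_T$ with the polynomial in \eqref{osc}, up to $O(1)$. For all other $\omega$ the length $r=r_\omega$ is bounded below, and the Bessel asymptotics give, for $\mu\ge1$,
$$\sum_\nu u_\nu P_\nu(\mu,r)=c_nb_\omega\,\mu^{\frac{n-1}2}\sin(\mu r-\beta)+O\big(e^{Cr}\mu^{\frac{n-3}2}\big).$$
Since $k$ decays rapidly, replacing $\mu^{(n-1)/2}$ by $\lambda^{(n-1)/2}$ in the convolution costs $O(e^{CT}\lambda^{(n-3)/2})$. It remains to sum over the $O(e^{C_1T})$ values of $\omega$. \qed

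\section{Sums over geodesic segments}
\subsection{Counting segments by their Jacobian}
The geometric input for Theorem \ref{main} is the following estimate.

\begin{theorem}\label{count}
There are $c_0>0$ and $C_0\ge1$, depending only on $X$, such that for all $x,y$ and all large $u$,
$$\#\{\omega:\ r_\omega\le C_0u,\ J_\omega\le e^u\}\ge c_0e^u.$$
\end{theorem}

Let $D$ be the diameter of $M/\Gamma$. It suffices to find a point $p\in M$ with $d(p,x)\le D$ and a set $\cS_p\subset S_pM\times[1,Cu]$ of measure at least $c$, such that for $(v,t)\in\cS_p$ and $q=\gamma_v(t)$,
\begin{equation}\label{goal}
u-1\le\log J(p,q)\le u,\qquad \sup_{p'\in \overline B(p,D),\ q'\in \overline B(q,D)}\log J(p',q')\le u+C.
\end{equation}
Indeed, the endpoints $q$ then fill a set of volume at least $ce^{u-1}$. The balls $\overline B(\omega y,D)$ cover $M$, so at least $c'e^u$ of them meet this set. Their centres satisfy $r_\omega\le Cu+2D$ and $J_\omega\le e^{u+C}$. Shifting $u$ by a constant gives the theorem.

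\subsection{Jacobi fields and distortion}
Call a segment $[p,q]$ of length $r\ge1$ {\it expanding from $p$}, with constants $\kappa,C>0$, if every normal Jacobi field with $Y(0)=0$ satisfies
\begin{equation}\label{expand}
|Y(t)|\le C|Y(s)|,\qquad |Y(t)|\le Ce^{-\kappa(r-t)}|Y(r)|\qquad(0\le t\le s\le r).
\end{equation}

\begin{lemma}\label{gradient}
If $[p,q]$ is expanding from $p$, then $|\nabla_q\log J(p,q)|\le C'$. Here $C'$ depends only on $\kappa$, $C$ and on bounds for the curvature tensor and its first covariant derivative.
\end{lemma}
\pf The radial derivative is bounded by \eqref{riccati}. Consider next a variation $\exp_p(tv_\theta)$ with $|v_\theta|=1$, whose variation field $Y$ has $|Y(r)|=1$. By \eqref{riccati} and \eqref{expand}, and by the Jacobi equation on $[0,1]$,
$$|Y(t)|+|Y'(t)|\le Ce^{-\kappa(r-t)}.$$
Use orthonormal frames that are parallel in $t$ and have $\theta$-derivative $O(|Y'(0)|)$ at $p$. At time $t$ their covariant $\theta$-derivative is $O(|Y'(0)|+\int_0^t|Y|)$. Hence $\|\partial_\theta\mathcal K(t)\|\le Ce^{-\kappa(r-t)}$.

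Differentiating the Riccati equation gives $(A^*(\partial_\theta U)A)'=-A^*(\partial_\theta\mathcal K)A$. Therefore
$$\partial_\theta U(s)=-\int_0^sB(t,s)^*\,\partial_\theta\mathcal K(t)\,B(t,s)\,dt,\qquad B(t,s)=A(t)A(s)^{-1}.$$
By \eqref{expand}, $\|B(t,s)\|\le C$. We conclude that
$$|\partial_\theta\log J|=\Big|\int_0^r\tr\partial_\theta U(s)\,ds\Big|\le C\int_0^r(r-t)e^{-\kappa(r-t)}dt\le C'.\qed$$

\subsection{Proof of Theorem \ref{count} for Anosov flows}\label{sec:anosov}
The vertical subspace lies in $E^u\oplus E^s$ and meets $E^s$ trivially \cite{E,Kl}. By compactness, a vertical vector $\zeta=\zeta^u+\zeta^s$ satisfies $|\zeta^s|\le C|\zeta^u|$. It follows that $|dG^t\zeta|\asymp|dG^t\zeta^u|$ for $t\ge0$. For the corresponding Jacobi field, \eqref{riccati} gives $|dG^t\zeta|\asymp|Y(t)|$ when $t\ge1$.

Thus all segments of length at least $1$ are expanding from both ends, with uniform constants; the range $s\le1$ in \eqref{expand} follows by compactness. Moreover, for $t\ge1$,
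\begin{equation}\label{anosov}
\log J(v,t)=\int_0^t\cH(G^sv)\,ds+O(1)\ge ct-C.
\end{equation}
By Lemma \ref{gradient}, $\log J$ has bounded gradient on $\{d(p,q)\ge1\}$. Take $p=x$ and $\cS_p=\{(v,t):u-1\le\log J(v,t)\le u\}$. By \eqref{riccati} and \eqref{anosov}, each $v$ contributes a set of times of measure at least $c$, contained in $[cu,Cu]$. This proves \eqref{goal}. \qed

\subsection{Distortion in nonpositive curvature}
Now let $X$ be nonpositively curved and not flat. The rank rigidity theorem \cite{Ba,BuS} gives a Riemannian product
$$M=M_0\times M_1\times\dots\times M_l .$$
Here $M_0$ is a symmetric space, possibly with a Euclidean factor or reduced to a point. Each $M_i$, $i\ge1$, is an irreducible non-flat factor containing a {\it rank one} geodesic, that is, one with no nonzero parallel normal Jacobi field. In proving Theorem \ref{count} we may replace $\Gamma$ by a subgroup of finite index, so we assume that $\Gamma$ preserves each factor. Superscripts denote components.

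Choose $w\in SM$ with $\Ric(w,w)<0$ such that each $w^i$, $i\ge1$, is nonzero and tangent to a rank one geodesic. If $l=0$ this is possible because $X$ is not flat. If $l\ge1$ it is possible because $\mathcal K$ cannot vanish identically along a rank one geodesic.

\begin{lemma}\label{rankone}
Let $i\ge1$ and $\bar w=w^i/|w^i|$. There are $L_0,L_1>0$ and a neighbourhood $\cU_i$ of $\bar w$ in $SM_i$ with the following property. Let $v\in\cU_i$ and $t_1,t_2\ge L_1$, and let $\sigma$ be a segment whose ends are within $D$ of $\gamma_v(-t_1)$ and $\gamma_v(t_2)$. Then $\sigma$ contains a subsegment $\sigma[\tau-L_0,\tau+L_0]$ such that $d(\sigma(\tau),\gamma_v(0))\le1$ and every normal Jacobi field along $\sigma$ satisfies
\begin{equation}\label{double}
|Y(\tau)|\le\tfrac12\max|Y(\tau\pm L_0)|.
\end{equation}
\end{lemma}
\pf The norm of a Jacobi field is convex, and a Jacobi field bounded on $\reals$ is parallel. We claim that for some $L_0$, \eqref{double} holds whenever $\sigma'(\tau)$ lies in a small neighbourhood $\mathcal V$ of $\bar w$. Otherwise a limit of normalized counterexamples with $L_0\to\infty$ would be a nonzero bounded normal Jacobi field along $\gamma_{\bar w}$.

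Next let $v\to\bar w$ and $t_1,t_2\to\infty$. By convexity of the distance, any sequence of segments $\sigma$ as in the statement subconverges to a complete geodesic at bounded distance from $\gamma_{\bar w}$. By the flat strip theorem this geodesic is $\gamma_{\bar w}$, up to a shift of the parameter. So $\sigma$ is eventually tangent to a vector of $\mathcal V$ based near $\gamma_v(0)$. \qed

\smallskip
Let $\cU\subset S(M/\Gamma)$ be the image of a small neighbourhood of $w$. We require that on this neighbourhood $|v^i|\ge c$ and $v^i/|v^i|\in\cU_i$ for $i\ge1$, and that $\Ric(G^tv,G^tv)\le-c$ for $|t|\le c$. Since $U\ge0$, the function $f=\tr U\ge0$ obeys $f'\ge-f^2-\Ric$. Hence there is $c_1>0$ such that, for every $v$ and $t\ge1$,
\begin{equation}\label{growth}
\partial_t\log J(v,t)\ge c_1\qquad\text{if }G^tv\in\cU\ \text{ or }\ -G^tv\in\cU.
\end{equation}

Let $\cE_m$ be the set of $v$ such that, for every $s\ge m$, the orbit of $v$ spends time at least $s/m$ in $\cU$ during each of the intervals $[0,s]$ and $[-s,0]$. These sets increase with $m$. Their union $\cE$ is invariant under the flow, and by Birkhoff's theorem it contains almost all of $\cU$.

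\begin{lemma}\label{distortion}
For each $m$ there is $C_m$ with the following property. Suppose $v\in\cU\cap\cE_m$, $G^tv\in\cE_m$ and $t\ge C_m$, and let $[p,q]$ be a lift of $\gamma_v[0,t]$. Then $\log J$ oscillates by at most $C_m$ on $\overline B(p,D)\times\overline B(q,D)$.
\end{lemma}
\pf The Jacobian $\Theta=J/d^{\,n-1}$ of the exponential map is the product of the corresponding functions $\Theta_i$ of the factors. It suffices to treat each $\log\Theta_i$.

On $M_0$ the Euclidean factor contributes $1$. On the remaining part $\Theta_0(p,q)=\prod_j\sinh\alpha_j/\alpha_j$, where the $\alpha_j$ are the singular values of $\operatorname{ad}\zeta$ on the tangent space at $p$, and $\zeta=\exp_p^{-1}q$. They are Lipschitz in $\zeta$, and $\exp_p^{-1}$ is $1$-Lipschitz. So $\log\Theta_0$ is Lipschitz in $q$, and by symmetry in $p$.

Let $i\ge1$, and let $\sigma=[p',q']\subset M_i$ have its ends within $D$ of $p^i$ and $q^i$. The projection of $\gamma_v$ to $M_i$ has constant speed between $c$ and $1$. Fix $L_2$ with $cL_2\ge L_1+2L_0+2$.

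Let $0\le s\le t$. Since $G^tv\in\cE_m$, the interval $[t-s,t]$ contains at least $c's-C$ times at which the orbit is in $\cU$, separated by $L_2$ from one another and from $0$ and $t$. Here $c'$ and $C$ depend on $m$. Apply Lemma \ref{rankone}, translated by elements of $\Gamma$, at these times. We obtain as many non-overlapping intervals $[\tau,\tau+L_0]$ on $\sigma$, all within $s+D+1$ of $q'$.

If $Y$ is a normal Jacobi field vanishing at $p'$, then $|Y|$ is nondecreasing. By \eqref{double} it at least doubles across each of these intervals. Hence $\sigma$ is expanding from $p'$, with constants depending only on $m$. The same argument, using $v\in\cE_m$, shows that $\sigma$ is expanding from $q'$. By Lemma \ref{gradient}, $\log\Theta_i$ has bounded gradient on the product of the two balls. \qed

\subsection{Proof of Theorem \ref{count} in nonpositive curvature}
Let $\mu_L$ be the Liouville measure. Fix $m_0$ such that $\mathcal A=\cU\cap\cE_{m_0}$ has positive measure. The function $J(v,t)$ is increasing in $t$, and by \eqref{growth} we have $\log J(v,t)\ge ct-C$ for $v\in\mathcal A$ and $t\ge1$. Put
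$$\cS=\{(v,t):\ v\in\mathcal A,\ u-1\le\log J(v,t)\le u\}.$$
For large $u$, \eqref{riccati} shows that $cu\le t\le Cu$ on $\cS$ and that $(\mu_L\times dt)(\cS)\ge c_2>0$, with $c_2$ independent of $u$.

The map $(v,t)\mapsto(v',t)=(G^tv,t)$ preserves $\mu_L\times dt$. Fix $v'$ and suppose that $(G^{-t}v',t)\in\cS$. By the symmetry of $J$ we have $\log J(-v',t)\in[u-1,u]$, and by \eqref{growth} we have $\partial_t\log J(-v',t)\ge c_1$. As $J(-v',\cdot)$ is increasing, such $t$ form a set of measure at most $1/c_1$.

Since $\cE$ is invariant, the part of $\cS$ on which $G^tv\notin\cE_m$ therefore has measure at most $\mu_L(\cE\setminus\cE_m)/c_1$. Fix $m\ge m_0$, independent of $u$, for which this is less than $c_2/2$. By Fubini's theorem, the rest of $\cS$ has a fibre of measure at least $c$ over some point of $M/\Gamma$. Lift this point to $p\in\overline B(x,D)$ and call the lifted fibre $\cS_p$. Lemma \ref{distortion} gives \eqref{goal}. \qed

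\subsection{The variance in negative curvature}
The next lemma is needed only for Theorem \ref{sharp}.

\begin{lemma}\label{variance}
Let $X$ be negatively curved and $x\ne y$. As $s,u\to\infty$,
$$\sum_{r_\omega>s}b_\omega^2=O(1/s),\qquad \sum_{J_\omega\le e^u}b_\omega=O(ue^{u/2}).$$
For almost every $x$ and every $y\ne x$,
$$W_y(u):=\sum_{J_\omega>e^u}b_\omega^2\sim\frac{n\sigma_nh_L}{Vu}.$$
\end{lemma}
\pf By section \ref{sec:anosov}, $\log J(x,\cdot)$ has bounded gradient outside $B(x,1)$. Comparing with integrals over disjoint balls about the points $\omega y$, we get for large $s$
$$\sum_{s\le r_\omega\le s+1}J_\omega^{-1}\le C\int_{s-1\le d(x,q)\le s+2}\frac{dq}{J(x,q)}\le C.$$
This gives the first estimate. The second follows as well, because $J_\omega\le e^u$ implies $r_\omega\le Cu$ and $b_\omega\le Ce^{u/2}J_\omega^{-1}$.

The Liouville measure is ergodic, and $\int\cH\,d\mu_L=h_L$ by Pesin's formula. So for almost every $x$, almost every $v\in S_xX$ has an equidistributed forward orbit. For such $v$, \eqref{anosov} shows that the time $t_u(v)$ at which $\log J(v,t)=u$ satisfies $t_u(v)\sim u/h_L$.

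Let $f\ge0$ be continuous on $X$, supported in $B(y,\delta)$, with $\int f=1$. Unfolding to $M$ gives
$$\int_Xf(y')W_{y'}(u)\,dy'=\int_{S_xX}\int_{t_u(v)}^\infty f(\gamma_v(t))\,\frac{dt}{t^2}\,dv.$$
The inner integral is $O(\|f\|_\infty/u)$ uniformly in $v$. For almost every $v$ it is asymptotic to $1/(Vt_u(v))$, by partial integration. By dominated convergence the whole expression is asymptotic to $n\sigma_nh_L/(Vu)$. Finally, for small $\delta$, large $u$ and $y'\in B(y,\delta)$, the gradient bound gives
$$e^{-C\delta}W_{y'}(u+1)\le W_y(u)\le e^{C\delta}W_{y'}(u-1).$$
Let $u\to\infty$ and then $\delta\to0$. \qed

\section{Proof of Theorem \ref{main}}\label{sec:main}
\subsection{A resonance inequality}
The following lemma makes no assumption on linear relations among the frequencies.

\begin{lemma}\label{resonance}
Let $G(\lambda)=\sum a_\omega e^{i\lambda r_\omega}$ be a finite sum with $a_\omega\ge0$ and $r_\omega\in\reals$. Let $B_1,\dots,B_K$ be disjoint sets of indices, with $|B_s|=N_s$ and $a_\omega\ge\alpha_s\ge0$ on $B_s$. For integers $1\le m_s\le N_s$ put
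$$\varrho=\sum_s\alpha_s\sqrt{m_s(N_s-m_s+1)},\qquad Q=\prod_s\binom{N_s+1}{m_s}.$$
Then for $0<Y<Z$,
$$\max_{Y\le\lambda\le Z}2\re G(\lambda)\ge\varrho-8\,G(0)\,Q\,Y/Z.$$
\end{lemma}
\pf Write $f_1\succeq f_2$ if $f_1-f_2$ is an exponential sum with nonnegative coefficients. This relation is preserved under multiplication by any sum $\succeq0$.

Consider one block and drop the index $s$. Let $e_m$ be the $m$-th elementary symmetric polynomial in the functions $e^{i\lambda r_\omega}$, $\omega\in B$. Then $e_1e_{m-1}\succeq me_m$ and $\overline{e_1}\,e_m\succeq(N-m+1)e_{m-1}$. Thus $\cR_B=\sqrt{N-m+1}\,e_{m-1}+\sqrt m\,e_m$ satisfies
$$(e_1+\overline{e_1})\,\cR_B\succeq\sqrt{m(N-m+1)}\ \cR_B.$$
For $\cR=\prod_s\cR_{B_s}$ we obtain $2(\re G)|\cR|^2\succeq\varrho|\cR|^2$.

The function $\Phi(\lambda)=(1-|\lambda|/Z)_+$ has nonnegative Fourier transform. Hence
$$\int2(\re G)|\cR|^2\Phi\ge\varrho I,\qquad\text{where }I=\int|\cR|^2\Phi .$$
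Expanded without collecting terms, $\cR$ is a sum of $Q$ exponentials with positive coefficients. Let $E$ be the sum of the squares of these coefficients. Keeping only the diagonal terms gives $I\ge ZE$, while the Cauchy--Schwarz inequality gives $|\cR|^2\le QE$.

Let $\mathfrak m$ be the maximum in the statement. Since $\re G$ is even and $|\mathfrak m|\le2G(0)$,
$$\varrho I\le\mathfrak mI+\int_{-Y}^Y(2\re G-\mathfrak m)|\cR|^2\Phi\le\mathfrak mI+8G(0)YQE.$$
Divide by $I$. \qed

\subsection{Choice of the segments}
Put $L=\log\Lambda$, $\ell=\log L$, $K=\lfloor\ell\rfloor$, and for $1\le s\le K$ let
$$N_s=2^s\lceil L\rceil,\qquad m_s=\Big\lfloor\frac{L}{10s^2\log K}\Big\rfloor.$$
Apply Theorem \ref{count} with $c_0e^u=3N_s$; note that $u\le2\ell$ for large $\Lambda$. It provides $3N_s$ elements with $r_\omega\le2C_0\ell$ and $J_\omega\le CN_s$. At most $C\sqrt L\le N_s$ of them have $r_\omega\le\ell/(2C_1)$, and $N_1+\dots+N_{s-1}<N_s$. So we can choose successively disjoint sets $B_s$ with $|B_s|=N_s$, on which
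$$\frac{\ell}{2C_1}\le r_\omega\le2C_0\ell,\qquad b_\omega\ge\alpha_s:=\frac c{\ell\sqrt{N_s}}.$$

Let $T=4C_0\ell$. Fix $\chi\in C_0^\infty((0,1))$ with $\chi\ge0$ and $\chi=1$ on $[1/(8C_0C_1),1/2]$, and set
$$G(\lambda)=\sum_\omega b_\omega\,\chi(r_\omega/T)\,e^{i\lambda r_\omega}.$$
Then $G(0)=L^{O(1)}$. The inequality $\binom Nm\le(eN/m)^m$ gives, for large $\Lambda$,
$$\log Q\le\frac L{10\log K}\sum_{s\le K}\frac{s\log2+2\log s+\log\log K+C}{s^2}\le\frac L{10}.$$
On the other hand,
$$\varrho\ge\frac c\ell\sum_{s\le K}\sqrt{m_s}\ge\frac c\ell\sqrt{\frac L{\log K}}\sum_{s\le K}\frac1s\ge c\,\frac{\sqrt{L\log\ell}}\ell .$$
By Lemma \ref{resonance} there is $\lambda\in[2\sqrt\Lambda,\Lambda/2]$ with
\begin{equation}\label{largeG}
|G(\lambda)|\ge c\,\sqrt{L\log\ell}\,/\ell .
\end{equation}

\subsection{Values of both signs}
Define $k$ by $\widehat k=\chi$, and let $\delta=1/(16C_0C_1)$. There is a Schwartz function $k^0\ge|k|$ whose Fourier transform is supported in $[-\delta,\delta]$. To construct it, take a Schwartz function $\theta\ge0$ with Fourier transform supported there and with $\theta\ge1$ on $[0,1]$, and put
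$$k^0(s)=\sum_{j\in\bf Z}\theta(s-j)\max_{[j,j+1]}|k|.$$

Write $R=R_{x,y}$, and let $\lambda$ be as in \eqref{largeG}. Since $T=O(\log_2\lambda)$, Proposition \ref{pretrace} gives
\begin{gather*}
\lambda^{-\frac{n-1}2}|(k_T*R)(\lambda)|=\tfrac12c_n|G(\lambda)|+o(1),\\
\lambda^{-\frac{n-1}2}(k^0_T*R)(\lambda)=O(e^{C_1\delta T})=O(L^{1/4}).
\end{gather*}
Fix a sign, and let $W\ge0$ be the supremum of $(\pm F_{x,y})_+$ on $[\sqrt\Lambda,\Lambda]$. As $|R|=2(\pm R)_+\mp R$, we have
$$|k_T*R|\le k_T^0*|R|\le2\,k_T^0*(\pm R)_++|k_T^0*R|.$$
The function $R$ grows polynomially, so the range $|\mu-\lambda|>\lambda/2$ contributes $O(1)$ to the first convolution on the right. Therefore $|G(\lambda)|\le CW+O(L^{1/4})$, where $C$ depends only on $X$. Together with \eqref{largeG}, this proves Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{sharp}}\label{sec:sharp}
Averaging against $k_T\ge0$ shows that \eqref{lower} follows from \eqref{exact}, so we prove \eqref{exact}. We take $x,y$ random, independent of each other and of the $\xi_{j,i}$, and distributed by the normalized volume of $g_0$. By Fubini's theorem it suffices to prove \eqref{exact} almost surely on this larger space.

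\subsection{Independence of the lengths}
Let $m\to\infty$ through the integers, and put
$$\Lambda=2^m,\qquad L=\log\Lambda,\qquad T_*=2L^a,\qquad j=\lceil C_2T_*\rceil,$$
where $C_2$ is a large constant chosen below. Note that $j^j=\Lambda^{o(1)}$. Delete the $j$-th level from \eqref{metric}, call the resulting metric $g'$, and mark its lengths, Jacobians and amplitudes by a prime. Let
$$\Sigma=\{\omega:r'_\omega\le T_*+1\}.$$
Then $|\Sigma|\le e^{CT_*}$, and $\Sigma$ contains all $\omega$ with $r_\omega\le T_*$. The constants in this subsection are uniform over the family \eqref{metric}.

For $\omega\in\Sigma$, restoring the $j$-th level changes the segment $\gamma_\omega=[x,\omega y]$ in $C^1$, and the numbers $r_\omega$ and $J_\omega$, by
\begin{equation}\label{small}
O(j^{-j}e^{Cj}).
\end{equation}
To see this, differentiate the equation $\exp_x\zeta=\omega y$ along the linear path of conformal factors. Then use $\|(d\exp_x)^{-1}\|\le C$ and Gronwall's inequality for the geodesic and Jacobi equations.

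Let $\epsilon_*=e^{-C_3T_*}$. Call the stage $m$ {\it separated} if, in the metric $g'$, each $\gamma_\omega$ with $\omega\in\Sigma$ is at distance more than $\epsilon_*$ from all points of $\Gamma x\cup\Gamma y$ other than its own two ends.

\begin{lemma}\label{indep}
For suitable $C_2$ and $C_3$, the stage $m$ is separated with probability at least $1-e^{-T_*}$. On this event there are distinct indices $i(\omega)$, $\omega\in\Sigma$, determined by $x,y,g'$, with the following property. Condition on the data $\cF$ consisting of $x$, $y$ and all the variables $\xi$ except the $\xi_{j,i(\omega)}$. Then $(r_\omega)_{\omega\in\Sigma}$ is distributed on a box $\prod I_\omega$ with $|I_\omega|\ge\Lambda^{-o(1)}$, and its density is $1+o(1)$ times the uniform one. Both $o(1)$ terms are uniform.
\end{lemma}
\pf We work in the metric $g'$. Suppose that $\gamma_\omega$ passes within $\epsilon_*$ of a point of $\Gamma x\setminus\{x\}$. Since $\exp_x^{-1}$ is $1$-Lipschitz, its initial direction lies in one of at most $e^{CT_*}$ caps of radius $C\epsilon_*$, which do not depend on $y$. This confines $y$ to a set of volume at most $e^{CT_*}\epsilon_*^{n-1}$. Points of $\Gamma y$ are handled by exchanging $x$ and $y$. The first assertion follows for large $C_3$.

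Assume that the stage is separated. Then all the $\gamma_\omega$ are longer than $\epsilon_*$, and their projections to $X$ meet $B(x,\epsilon_*)$ only in their initial radii. Two of these radii make an angle at least $\epsilon_*e^{-CT_*}$, since otherwise the longer segment would pass within $\epsilon_*$ of the end of the shorter one.

Let $z_\omega\in X$ be the midpoint of the radius belonging to $\omega$. Its distance from every other projected segment is at least $\epsilon_*^2e^{-CT_*}$, which exceeds $100e^{-j}$ if $C_2$ is large. Choose the least $i(\omega)$ with $d_0(z_\omega,z_{j,i(\omega)})\le e^{-j}$. Then $\psi_{j,i(\omega)}=1$ on the $d_0$-ball of radius $e^{-j}$ about $z_\omega$. By \eqref{small}, its support misses all the other segments, whatever the values of the variables of level $j$.

The first variation formula for the metric $g$ reads
$$\frac{\partial r_{\tilde\omega}}{\partial\xi_{j,i(\omega)}}=j^{-j}\int_{\gamma_{\tilde\omega}}\psi_{j,i(\omega)}\,ds .$$
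This vanishes for $\tilde\omega\in\Sigma\setminus\{\omega\}$. For $\tilde\omega=\omega$ it is at least $cj^{-j}e^{-j}$, and by \eqref{small} it is constant up to a factor $1+O(j^{-j}e^{Cj})$. Thus, given $\cF$, each $r_\omega$ is an increasing and almost affine function of its own variable alone. Since $|\Sigma|\,j^{-j}e^{Cj}\to0$, the lemma follows. \qed

\smallskip
By the Borel--Cantelli lemma, almost surely all large stages are separated. On a separated stage $r'_\omega>\epsilon_*$, so $\sum_\Sigma b'_\omega\le e^{Cj}=\Lambda^{o(1)}$. Put
$$S_T(\lambda)=\sum_{\omega\in\Sigma}b'_\omega\,\widehat k(r'_\omega/T)\sin(\lambda r_\omega-\beta).$$
The coefficients of this sum depend only on $\cF$. By Proposition \ref{pretrace} and \eqref{small}, almost surely
\begin{equation}\label{model}
\lambda^{-\frac{n-1}2}(k_T*N_{x,y})(\lambda)=c_nS_T(\lambda)+o(1),
\end{equation}
uniformly for $\Lambda\le\lambda\le2\Lambda$ and $1\le T\le T_*$.

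Fix $0<\eps<1/2$. Let $\Sigma_\pm=\{\omega\in\Sigma:J'_\omega>L^{1\pm\eps}\}$, and define the $\cF$-measurable quantities
$$v_-=\sum_{\Sigma_-}(b'_\omega)^2,\qquad v_+=\sum_{\Sigma_+}(b'_\omega)^2\,\widehat k(r'_\omega/L^a)^2.$$
We apply Lemma \ref{variance} to $g$. The terms with $r_\omega>L^{a/2}$ are negligible, and $\widehat k(r'_\omega/L^a)=1+o(1)$ on the others. In view of \eqref{small}, almost surely
\begin{equation}\label{vpm}
v_\pm\sim\frac{n\sigma_nh_L}{(1\pm\eps)V\log L},\qquad\sum_{\Sigma\setminus\Sigma_-}b'_\omega=O\big(L^{\frac{1-\eps}2}\log L\big).
\end{equation}

\subsection{The upper bound}
Let $S_T^-$ be the part of $S_T$ indexed by $\Sigma_-$, and condition on $\cF$ at a separated stage. For fixed $\lambda\in[\Lambda,2\Lambda]$, Lemma \ref{indep} shows that the joint density of the phases $\lambda r_\omega$ modulo $2\pi$ is at most twice the uniform one.

For uniform $\theta$ we have ${\bf E}\,e^{s\sin\theta}\le e^{s^2/4}$. Since $|\widehat k|\le1$, Chernoff's inequality gives
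$${\bf P}\left(|S^-_T(\lambda)|>\sqrt{(1+\eps)v_-L}\ \Big|\ \cF\right)\le4\Lambda^{-1-\eps}.$$
Take a net of mesh $\Lambda^{-\eps/4}$ in $[\Lambda,2\Lambda]\times[1,T_*]$. It has $O(\Lambda^{1+\eps/2}T_*)$ points, so the probability that the bound fails at one of them is summable in $m$. The derivatives of $S^-_T(\lambda)$ in $\lambda$ and $T$ are at most $\Lambda^{o(1)}$, so the bound extends to the whole rectangle with an error $o(1)$.

By the Borel--Cantelli lemma, \eqref{model} and \eqref{vpm}, the left side of \eqref{exact} is almost surely at most $\mathfrak c(g)\sqrt{(1+\eps)/(1-\eps)}$.

\subsection{The lower bound}
Take $T=L^a$, and write $a_\omega$ for the coefficients of $S_T$. Put $t=\sqrt{(1-\eps)v_+L}$. Condition on $\cF$, assuming that the stage is separated and that $v_+\ge L^{-\eps/2}$. By \eqref{vpm} this event has probability tending to $1$.

We use Kolmogorov's exponential bound \cite[Theorem 5.2.2]{St}. Suppose that independent centred variables are bounded by $B$ and have total variance $s^2$, and let $\gamma>0$. Then their sum exceeds $t$ with probability at least $\exp(-(1+\gamma)t^2/2s^2)$, provided that $t/s$ is large and $tB/s^2$ is small in terms of $\gamma$.

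Let $\theta_\omega$ be independent uniform phases. For $\sum_{\Sigma_+}a_\omega\sin\theta_\omega$ we have $s^2=v_+/2$ and $B\le L^{-(1+\eps)/2}$. So $t/s\to\infty$ and $tB/s^2=O(L^{-\eps/4})$. The sum over $\Sigma\setminus\Sigma_+$ is independent of this one and symmetric. Taking $\gamma=\eps/2$, we get
\begin{equation}\label{tail}
{\bf P}\Big(\sum_\Sigma a_\omega\sin\theta_\omega\ge t\Big)\ge\tfrac12\Lambda^{-1+\eps/2}.
\end{equation}

It remains to find many values of $\lambda$ that behave as pairwise independent trials. By Lemma \ref{indep} we may assume, at the cost of $o(1)$ in probability, that the $r_\omega$ are independent and uniform on the $I_\omega$. Put $\eta=\eps/100$. For large $m$ we have $|\Sigma|\le\Lambda^\eta$, $\sum|a_\omega|\le\Lambda^\eta$ and $|I_\omega|\ge\Lambda^{-\eta}$.

Choose greedily a set $\mathcal L\subset[\Lambda,2\Lambda]$ such that any two distinct $\lambda,\lambda'\in\mathcal L$ satisfy
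$$|s\lambda+s'\lambda'|\ge\Lambda^{8\eta}\qquad\text{for all integers }s,s'\text{ with }0<\max(|s|,|s'|)\le\Lambda^{6\eta}.$$
Each chosen point excludes a set of measure $O(\Lambda^{20\eta})$, so we can arrange that $|\mathcal L|\ge c\Lambda^{1-20\eta}$. For such $s,s'$ we have
$$\big|{\bf E}\,e^{i(s\lambda+s'\lambda')r_\omega}\big|\le2\Lambda^{-7\eta}.$$
By the Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}, the law of $(\lambda r_\omega,\lambda'r_\omega)$ modulo $2\pi$ differs from the uniform law by $O(\Lambda^{-6\eta})$ on every rectangle.

Divide the circle into $q=\lceil\Lambda^{2\eta}\rceil$ equal arcs, and round each phase to the midpoint of its arc. This changes the sums by $O(\Lambda^{-\eta})$. Each pair of arcs has probability $q^{-2}(1+O(\Lambda^{-2\eta}))$. Multiplying over $\omega\in\Sigma$, we see that the rounded phases at $\lambda$ and $\lambda'$ are jointly uniform up to a factor $1+O(\Lambda^{-\eta})$.

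Let $E_\lambda$ be the event that the rounded sum at $\lambda$ is at least $t-1$. Let $p$ be the probability of the same event for uniform phases. Then, uniformly in $\lambda\neq\lambda'$,
$${\bf P}(E_\lambda)=(1+o(1))p,\qquad{\bf P}(E_\lambda\cap E_{\lambda'})=(1+o(1))p^2,$$
and $p|\mathcal L|\to\infty$ by \eqref{tail}. By Chebyshev's inequality, with probability tending to $1$ some $\lambda\in\mathcal L$ has $S_T(\lambda)\ge t-2$.

Events whose probabilities tend to $1$ occur infinitely often almost surely. The same argument applies to $-S_T$. By \eqref{model} and \eqref{vpm}, the left side of \eqref{exact} is almost surely at least $\mathfrak c(g)\sqrt{(1-\eps)/(1+\eps)}$ for each sign. Letting $\eps\to0$ along a sequence completes the proof of Theorem \ref{sharp}. \qed

\begin{thebibliography}{BuS}
\bibitem[Ba]{Ba} W. Ballmann, Nonpositively curved manifolds of higher rank, Ann. of Math. 122 (1985), 597--609.
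\bibitem[Be]{Be} P. B\'erard, On the wave equation on a compact Riemannian manifold without conjugate points, Math. Z. 155 (1977), 249--276.
\bibitem[BS]{BS} A. Bondarenko and K. Seip, Large greatest common divisor sums and extreme values of the Riemann zeta function, Duke Math. J. 166 (2017), 1685--1701.
\bibitem[Bo]{Bo} Y. Bonthonneau, The $\Theta$ function and the Weyl law on manifolds without conjugate points, Doc. Math. 22 (2017), 1275--1283.
\bibitem[BuS]{BuS} K. Burns and R. Spatzier, Manifolds of nonpositive curvature and their buildings, Publ. Math. IH\'ES 65 (1987), 35--59.
\bibitem[Di]{Di} P. Dimakis, Off-diagonal bounds for spectral projector kernels, arXiv:2609.33957.
\bibitem[DK]{DK} K. Drach and V. Kaloshin, Prevalence of sparsity for negatively curved metrics, arXiv:2610.12351.
\bibitem[DT]{DT} M. Drmota and R. Tichy, Sequences, discrepancies and applications, Lecture Notes in Math. 1651, Springer, 1997.
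\bibitem[E]{E} P. Eberlein, When is a geodesic flow of Anosov type? I, J. Differential Geom. 8 (1973), 437--463.
\bibitem[FT]{FT} J. Friedman and J.-P. Tillich, Generalized Alon--Boppana theorems and error-correcting codes, SIAM J. Discrete Math. 19 (2005), 700--718.
\bibitem[JP]{JP} D. Jakobson and I. Polterovich, Estimates from below for the spectral function and for the remainder in local Weyl's law, Geom. Funct. Anal. 17 (2007), 806--838.
\bibitem[K]{K} A. Karnaukh, Spectral count on compact negatively curved surfaces, Ph.D. thesis, Princeton, 1996.
\bibitem[Ka]{Ka} A. Katok, Entropy and closed geodesics, Ergodic Theory Dynam. Systems 2 (1982), 339--365.
\bibitem[Ke]{Ke} B. Keeler, A logarithmic improvement in the two-point Weyl law for manifolds without conjugate points, arXiv:1905.05136.
\bibitem[Kl]{Kl} W. Klingenberg, Riemannian manifolds with geodesic flow of Anosov type, Ann. of Math. 99 (1974), 1--13.
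\bibitem[La]{La} Y. Lamzouri, Sharp omega results for the divisor and circle problems, arXiv:2605.21476.
\bibitem[LPS]{LPS} H. Lapointe, I. Polterovich and Yu. Safarov, Average growth of the spectral function on a Riemannian manifold, Comm. Partial Differential Equations 34 (2009), 581--615.
\bibitem[Ma]{Ma} K. Mahatab, Omega results for the divisor and circle problems using the resonance method, arXiv:2504.17032.
\bibitem[Mo]{Mo} J. Moy, Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels, arXiv:2610.09869.
\bibitem[NS]{NS} M. Navon and A. Samorodnitsky, Linear programming bounds for codes via a covering argument, Discrete Comput. Geom. 41 (2009), 199--207.
\bibitem[S1]{S1} K. Soundararajan, Omega results for the divisor and circle problems, Int. Math. Res. Not. (2003), 1987--1998.
\bibitem[S2]{S2} K. Soundararajan, Extreme values of zeta and $L$-functions, Math. Ann. 342 (2008), 467--486.
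\bibitem[So]{So} A. Sourmelidis, An additive application of the resonance method, arXiv:2411.14221.
\bibitem[St]{St} W. Stout, Almost sure convergence, Academic Press, 1974.
\end{thebibliography}
\end{document}
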